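\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\rmd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}

\title{Constant scalar curvature cannot be decided}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In K\"ahler geometry, stability conditions translate the existence of constant scalar curvature metrics into algebra. For toric manifolds they become an inequality for convex functions on a polytope, and for toric surfaces this inequality can be checked in finitely many steps. We show that no such procedure exists in dimension $n\ge9$: both the existence of a constant scalar curvature K\"ahler metric and K-polystability are undecidable for smooth polarized toric varieties. More precisely, from any two-counter machine $M$ we compute a smooth polarized toric ninefold $(X,H)$ such that
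\[
    M\text{ halts}
    \quad\Longleftrightarrow\quad
    c_1(H)\text{ contains a K\"ahler metric of constant scalar curvature}.
\]

The proof treats the Donaldson--Futaki invariant as the Jensen gap of a martingale. A vanishing gap can tie the affine pieces of a convex function into an arbitrarily long chain, and we arrange that this chain is the run of $M$.
\end{abstract}

\noindent{\small\textbf{Keywords:} Constant scalar curvature; K-stability; toric manifolds; convex order; Jensen gaps; undecidability.\par}

\section{Introduction}\label{sec:introduction}

Let $P\subset\R^n$ be a polytope with rational vertices. Each facet $E$ is cut out by an affine function $\ell_E\ge0$ whose linear part is a primitive integer vector. The polytope is \emph{Delzant} if, at every vertex, these vectors form a lattice basis. It then determines a smooth projective toric variety $X_P$ with an ample $\mathbb Q$-line bundle $H_P$. Let $\sigma$ be the measure on $\partial P$ given on $E$ by $\rmd\sigma\wedge\rmd\ell_E=\pm\rmd x$. Donaldson~\cite{Do02} introduced the functional
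\begin{equation}\label{eq:DF}\tag{DF}
    L_P(f):=\int_{\partial P}f\,\rmd\sigma-A\int_Pf\,\rmd x,
    \qquad A:=\frac{\sigma(\partial P)}{|P|}.
\end{equation}
Up to a positive factor, its values on rational piecewise affine convex functions are the Donaldson--Futaki invariants of the toric degenerations of $(X_P,H_P)$. Here and below, piecewise affine functions are continuous and have finitely many pieces.

The class $c_1(H_P)$ contains a K\"ahler metric of constant scalar curvature (cscK) exactly when $L_P$ vanishes on affine functions and is positive on all other convex functions; see Proposition~\ref{prop:known}. This criterion involves infinitely many inequalities, and it leaves open the problem of testing them. For surfaces it suffices to consider functions with a single crease~\cite{Do02,Do09,WaZh11}. These form a finite-dimensional family, so Tarski's algorithm~\cite{Ta51} decides whether a metric exists. Finding criteria which can be evaluated from the combinatorial data in higher dimensions is the aim of the effective Yau--Tian--Donaldson problem; see Delcroix~\cite{De25}. We prove that for toric manifolds in general there is no such criterion.

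\begin{theorem}[Main result]\label{thm:main}
    Let $n\ge9$. There is no algorithm which decides, for a given Delzant polytope $P\subset\R^n$, whether $c_1(H_P)$ contains a cscK metric. There is also no algorithm which decides whether $(X_P,H_P)$ is K-polystable.
\end{theorem}

K-polystability may be understood with respect to all normal test configurations or only the toric ones. We do not know what happens for $3\le n\le8$.

\subsection*{Stability and counter machines}

A \emph{two-counter machine} has finitely many states and two counters with values in $\{0,1,2,\dots\}$. One state is the halting state. In every other state it performs one of two instructions:
\begin{itemize}
    \item \emph{Increment:} add one to a specified counter and pass to a state $\alpha'$.
    \item \emph{Test:} if a specified counter is zero, pass to $\alpha'$; otherwise subtract one from it and pass to $\alpha''$.
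\end{itemize}
A \emph{configuration} consists of a state and the two counter values. The machine starts in a given state with both counters zero. It \emph{cycles} if some configuration occurs twice.

\begin{theorem}[Machines and polytopes]\label{thm:machines}
    From a two-counter machine $M$ one can compute a Delzant polytope $P\subset\R^9$ such that $L_P\ge0$ on convex functions and the following holds.
    \begin{enumerate}
        \item[(i)] If $M$ halts, then $c_1(H_P)$ contains a cscK metric.
        \item[(ii)] If $M$ cycles, then $L_P$ vanishes on a rational piecewise affine convex function which is not affine. In particular, $(X_P,H_P)$ is not K-polystable and has no cscK metric.
        \item[(iii)] If $M$ neither halts nor cycles, then $L_P$ is positive on every piecewise affine convex function which is not affine, but $c_1(H_P)$ contains no cscK metric.
    \end{enumerate}
\end{theorem}

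No algorithm separates the machines which halt from those which cycle. Thus every stability notion which follows from the existence of a cscK metric and implies toric K-polystability is undecidable. We record two further consequences.

\begin{corollary}\label{cor:consequences}
    \leavevmode
    \begin{enumerate}
        \item[(i)] There is no computable function $B$ such that, for every Delzant polytope $P\subset\R^9$, toric K-polystability can be tested on convex functions with at most $B(P)$ affine pieces.
        \item[(ii)] If ZFC is consistent, there is a Delzant polytope $P\subset\R^9$ for which the existence of a cscK metric in $c_1(H_P)$ can be neither proved nor refuted in ZFC.
    \end{enumerate}
\end{corollary}

\subsection*{Polytopes and Jensen gaps}

Nonnegativity of $L_P$ on convex functions says that $A\,\rmd x$ and $\sigma$ are in convex order. By Strassen's theorem~\cite{St65}, a martingale kernel $(\pi_x)_x$ then carries the first measure to the second, and
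\[
    L_P(f)=A\int_P\Bigl[\int f\,\rmd\pi_x-f(x)\Bigr]\,\rmd x
\]
is a \emph{Jensen gap}. It vanishes when $f$ is affine along the steps of the martingale. The question is how complicated such a function can be forced to be.

Our starting point is a planar construction of Beiglb\"ock, Hasenbichler and Pammer~\cite[Section~3]{BeHaPa26}, made for a problem in martingale transport. They consider
\begin{equation}\label{eq:ladder}
    f(s,t)=\max\{\phi(s),\psi(t)\},
    \qquad
    \phi(s)=\sup_j\,(2^js-4^j),
    \qquad
    \psi(t)=\sup_j\,(2^jt-2\cdot4^j),
\end{equation}
and build martingales along segments on which $f$ is affine. The segments meet on the set $\{\phi=\psi\}$ and link the pieces of $\phi$ and $\psi$ into one infinite, self-similar chain. Comparing the Jensen gaps of two such martingales, they deduce that $f$ is not a countable sum of Lipschitz convex functions.

We take over the form of $f$ and the idea of linking its pieces by martingale steps which meet where the two functions agree. In~\cite{BeHaPa26} the chain is prescribed link by link. Here finitely many families of segments impose \emph{rules}, namely linear equations between dilates of convex functions of one variable, such as $\phi(2s)=4\phi(s)$. A crease at one point then forces a crease at another, and the chain generates itself. By letting one of the two functions be a sum, we obtain enough rules to run a machine. The weights along our chains are summable, so the failure of integrability studied in~\cite{BeHaPa26} does not occur. This part of the proof is given in Section~\ref{sec:construction}.

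In Section~\ref{sec:realization} we show that any Jensen gap with a rational piecewise affine density can be built into a Delzant polytope with four more dimensions. The realization has to be exact, since an arbitrarily small error could destroy the chain.

\subsection*{Related literature}

Donaldson~\cite{Do02} formulated the Yau--Tian--Donaldson conjecture for cscK metrics and proved it for toric surfaces~\cite{Do09}; see~\cite{Ap22} for an account of the toric theory. Uniform stability of the polytope is necessary for existence by Chen, Li and Sheng~\cite{ChLiSh14}, and sufficient by the work of Chen and Cheng~\cite{ChCh21}. For general polarized manifolds, correspondences with strengthened stability conditions are due to Boucksom and Jonsson~\cite{BoJo25}, Darvas and Zhang~\cite{DaZh25}, and Trusiani~\cite{Tr26}. Liu~\cite{Liu26} constructed a K-polystable fivefold without a cscK metric, whose instability comes from a single irrational crease. These results concern which condition characterizes existence. Theorem~\ref{thm:main} shows that no such condition can be tested by an algorithm.

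Effective results are known in restricted settings. Sufficient conditions on the polytope were given by Zhou and Zhu~\cite{ZhZh08} and by Delcroix and Jubert~\cite{DeJu22}. Spherical varieties are surveyed in~\cite{De25}, projective bundles are treated in~\cite{JuYi26}, and a numerical search for unstable polygons is carried out in~\cite{DeMo26}. We are not aware of an earlier undecidability result for K-stability or for cscK metrics. A result of similar flavor in mathematical physics is the undecidability of the spectral gap~\cite{CuPeWo15}.

Several of our tools have their own history. Majorization of measures was applied to toric stability by Sz\'ekelyhidi~\cite{Sz08}. The radial estimate in Lemma~\ref{lem:fibre} adapts that of~\cite{ZhZh08}. Encoding counters by prime powers goes back to Minsky~\cite{Mi67}, and Lemma~\ref{lem:inequalities} is close in spirit to Narendran's undecidability theorem for linear equations over polynomial semirings~\cite{Na96}. Signed sums of maxima as in Lemma~\ref{lem:unimodular} appear in~\cite{WaSu05}. The use of finite differences to solve equations in rational numbers is familiar from the easier Waring problem~\cite{Wr34}.

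\section{Stability, segments, and unimodular functions}\label{sec:structure}

We first state what we use from K\"ahler geometry. Let $\Ccal(P)$ be the set of lower semicontinuous convex functions $P\to(-\infty,\infty]$ which are integrable for both $\rmd x$ and $\sigma$.

\begin{proposition}\label{prop:known}
    Let $P$ be Delzant and suppose that $L_P\ge0$ on $\Ccal(P)$.
    \begin{enumerate}
        \item[(i)] If the only zeros of $L_P$ in $\Ccal(P)$ are the affine functions, then $c_1(H_P)$ contains a cscK metric and $(X_P,H_P)$ is K-polystable.
        \item[(ii)] If $L_P(f)=0$ for a continuous convex function $f$ which is not affine, then $c_1(H_P)$ contains no cscK metric. If $f$ is also rational and piecewise affine, it defines a normal toric test configuration which is not a product and has Donaldson--Futaki invariant zero.
    \end{enumerate}
\end{proposition}

\begin{proof}
    The polytope is called uniformly K-stable if $L_P(f)\ge c\int f\,\rmd\sigma$ for some $c>0$ and all convex $f\ge0$ vanishing at a fixed interior point. By~\cite[Section~4.2]{ChLiSh14}, this is equivalent to the absence of non-affine zeros, and it is necessary for the existence of a cscK metric. It is sufficient by~\cite{ChCh21}; see also~\cite[Theorem~1.12]{Li22}. A cscK manifold is K-polystable by~\cite{BeDaLu20}. The last assertion is the computation of the invariant of a toric degeneration in~\cite[Section~4.2]{Do02}.
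\end{proof}

\paragraph{Convex functions which are affine along segments.}
The next lemma allows us to copy a convex function from one place to another, and to add two of them.

\begin{lemma}\label{lem:segments}
    Let $I,J$ be open intervals and $Y$ an open box.
    \begin{enumerate}
        \item[(i)] A convex function on $Y\times I$ which is affine in the last variable has the form $u(y,t)=a(y)+bt$ with $b$ constant.
        \item[(ii)] Let $J\subset(0,\infty)$, and let $u(x,r,y)$ be convex on $\{x/r\in I,\ r\in J,\ y\in Y\}$. If $u$ is affine on each segment on which $x/r$ and $y$ are constant, then $u=rF_1(x/r)+F_2(y)$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    If $u$ is affine on an open segment, a supporting affine function at one of its points supports $u$ at all of them. Hence all one-sided directional derivatives of $u$ are constant along the segment. In (i), write $u=a(y)+b(y)t$ with $a,b$ locally Lipschitz. Differentiating in $y$ shows that $b$ is constant. In (ii), write $u=r\,a(x/r,y)+b(x/r,y)$. Both $r\,\partial_ya+\partial_yb$ and $\partial_1a+r^{-1}\partial_1b$ are independent of $r$ for fixed $x/r$ and $y$. Therefore $\partial_ya=0$ and $\partial_1b=0$.
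\end{proof}

\paragraph{When the boundary dominates the interior.}
Let $K=-K\subset\R^4$ be a polytope with nonempty interior. Suppose that each facet $E$ comes with a defining affine function $\ell_E\ge0$, not necessarily primitive, and define $\sigma$ as before. Put $d_E:=\ell_E(0)$ and $\theta_E:=|\operatorname{conv}(\{0\}\cup E)|/|K|$, and set
\[
    \Theta(K):=\sum_{E:\ d_E>11/10}\theta_E\,(5d_E)^4.
\]
We call $K$ \emph{thin} if, for some $b>0$, the last coordinate $t$ satisfies $|t|\le b$ on $K$ and $b\,|\partial_t\ell_E|\le\frac15$ for all $E$.

\begin{lemma}\label{lem:fibre}
    Let $h\ge0$ be convex and integrable on $K$. Suppose that $K$ is thin, or that $\Theta(K)\le\frac1{10}$ and $h(0)=0$. Then
    \[
        \int_{\partial K}h\,\rmd\sigma\ge\frac{45}{11}\int_Kh.
    \]
\end{lemma}

\begin{proof}
    Suppose that $K$ is thin. The integral of $h$ over a chord in the $t$-direction is at most $b$ times the sum of its values at the endpoints. On $E$, Lebesgue measure in the other three coordinates equals $|\partial_t\ell_E|\,\rmd\sigma$. Thus $\int_Kh\le\frac15\int h\,\rmd\sigma$.

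    In the second case, the integral over $\operatorname{conv}(\{0\}\cup E)$ equals $d_E\int_E\int_0^1h(sv)s^3\,\rmd s\,\sigma(\rmd v)$, and $h(sv)\le s\,h(v)$. If $d_E\le\frac{11}{10}$, it is at most $\frac{11}{50}\int_Eh\,\rmd\sigma$. Otherwise put $\varepsilon:=1/(5d_E)$. The range $s\ge1-\varepsilon$ contributes at most $\frac15\int_Eh\,\rmd\sigma$. For $p\in(1-\varepsilon)K$, Jensen's inequality on $p+\varepsilon K\subset K$ gives $h(p)\le\varepsilon^{-4}|K|^{-1}\int_Kh$. So the remaining range contributes at most $\theta_E(5d_E)^4\int_Kh$. Summing over the facets yields $\frac9{10}\int_Kh\le\frac{11}{50}\int h\,\rmd\sigma$.
\end{proof}

\paragraph{Unimodular functions.}
A maximum of finitely many rational affine functions with integer slopes is \emph{unimodular} if, at each point, the slopes $v_0,\dots,v_k$ of the functions attaining the maximum are such that $v_1-v_0,\dots,v_k-v_0$ extend to a lattice basis. Moving a facet by such a function will preserve the Delzant condition.

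\begin{lemma}\label{lem:unimodular}
    Let $h$ be a rational piecewise affine function on $\R^m$, and let $N$ be sufficiently divisible. Then $Nh$ is a sum of unimodular functions with signs $\pm1$. If $h$ is convex, then $Nh$ is a finite maximum of affine functions which becomes unimodular after an arbitrarily small change of their constant terms.
\end{lemma}

\begin{proof}
    Since $h$ is a difference of two convex rational piecewise affine functions, we may assume that it is convex. The conjugate $(Nh)^*$ is finite on a polytope $\Delta$, and its affine pieces subdivide $\Delta$. By the theorem of Knudsen, Mumford and Waterman~\cite[Chapter~III]{KKMS73}, for sufficiently divisible $N$ this subdivision is refined by a regular triangulation into unimodular lattice simplices; see also~\cite[Section~4]{HPPS21}. For $v\in\Delta$ put $\ell_v(q):=v\cdot q-(Nh)^*(v)$. Then $Nh$ is the maximum of $\ell_v$ over the vertices of the triangulation. Subtracting from each $\ell_v$ a small multiple of the height at $v$ of a rational convex function inducing the triangulation proves the second assertion.

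    For a closed simplex $\tau$ of the triangulation, let $h_\tau$ be the maximum of $\ell_v$ over its vertices. This function is unimodular. We have $\mathbf 1_\Delta=\sum_\tau(-1)^{\dim\Delta-\dim\tau}\mathbf 1_\tau$, where the sum runs over the simplices not contained in the relative boundary of $\Delta$. Multiply by the indicator function of the polytope $\{v\in\Delta:\ell_v(q)\ge t\}$ and take Euler characteristics. This gives
    \[
        \mathbf 1_{\{Nh(q)\ge t\}}=\sum_\tau(-1)^{\dim\Delta-\dim\tau}\,\mathbf 1_{\{h_\tau(q)\ge t\}},\qquad t\in\R.
    \]
    The signs therefore sum to one, and integration in $t$ yields $Nh=\sum_\tau(-1)^{\dim\Delta-\dim\tau}h_\tau$.
\end{proof}

\section{One machine, one Jensen gap}\label{sec:construction}

A \emph{gauge} on $\R^5$ will mean a function $\gamma=\max\{\gamma_0,\dots,\gamma_5\}$, where the $\gamma_j$ are rational linear forms whose gradients span a simplex with $0$ in its interior. A \emph{gap density} for $\gamma$ is a rational piecewise affine function $\eta$, with compact support in $\{\gamma<3\}$, such that $\int\eta u\ge0$ for every convex $u$ on $\{\gamma<3\}$. In particular, $\eta$ annihilates affine functions. This section proves the following statement, in which no polytope $P$ appears yet.

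\begin{proposition}\label{prop:gap}
    From a two-counter machine $M$ one can compute a gauge $\gamma$ and a gap density $\eta$ on $\R^5$ with the following properties.
    \begin{enumerate}
        \item[(a)] If $M$ does not halt, there is a convex $u:\R^5\to\R$ with $\int\eta u=0$ and $u=\gamma$ on $\{\gamma\ge1\}$. If $M$ cycles, $u$ can be taken rational and piecewise affine.
        \item[(b)] Suppose that $u$ is convex on a neighborhood of $\{\gamma\le3\}$, that $\int\eta u=0$, and that $u=\gamma$ on $\{2\le\gamma\le3\}$. Then $M$ does not halt. If $u$ is piecewise affine, $M$ cycles.
    \end{enumerate}
\end{proposition}

We first translate $M$ into inequalities between measures. Label the counters by the primes $p=2,3$, and encode the values $(a,b)$ by the point $\frac14\,2^{-a}3^{-b}$. Let $I_p$ denote push-forward under $x\mapsto x/p$, and write $\delta:=\delta_{1/4}$. The unknowns are finite positive measures on $(0,1)$: one measure $\mu_\alpha$ for each state, one measure $\mu_\alpha^0$ for each test state, and three measures $\tau_2,\tau_3,\tau$. We require
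\begin{equation}\label{eq:inequalities}
\begin{aligned}
    &\delta\le\mu_{\rm start},\qquad \mu_{\rm halt}=0,\\
    &\tau_p\le\delta+I_p\tau_p,\qquad \mu_\alpha\le\tau\le\delta+I_2\tau+I_3\tau
        &&\text{for all }p,\alpha,\\
    &I_p\mu_\alpha\le2\mu_{\alpha'}
        &&\text{if $\alpha$ increments $p$},\\
    &\mu_\alpha\le\mu^0_\alpha+2I_p\mu_{\alpha''},\qquad
      \mu^0_\alpha\le2\mu_{\alpha'},\qquad \mu^0_\alpha\le\tau_{5-p}
        &&\text{if $\alpha$ tests $p$}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:inequalities}
    If \eqref{eq:inequalities} has a solution, then $M$ does not halt, and if it has a finitely supported solution, then $M$ cycles. Conversely, if $M$ does not halt, there is a solution consisting of measures on $(0,\frac14]$ of mass at most $4$. If $M$ cycles, these can be taken finitely supported, with rational atoms and weights.
\end{lemma}

\begin{proof}
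    Let $\alpha_n$ be the state and $x_n$ the code of the counters at time $n$. Consider a solution. If $x$ is an atom of $\tau_p$, then either $x=\frac14$ or $px$ is again an atom. Since all atoms lie below $1$, those of $\tau_p$ have the form $\frac14p^{-a}$ with $a\ge0$. In the same way, every atom of $\tau$, and hence of each $\mu_\alpha$, is a code.

    We claim that $x_n$ is an atom of $\mu_{\alpha_n}$. This holds for $n=0$ and is preserved by increments. Suppose that $\alpha=\alpha_n$ tests $p$. If that counter is positive, then $x_n$ is not an atom of $\tau_{5-p}$, hence not of $\mu_\alpha^0$, and so $px_n$ is an atom of $\mu_{\alpha''}$. If the counter is zero, then $px_n$ is not a code, so $x_n$ is an atom of $\mu^0_\alpha$ and therefore of $\mu_{\alpha'}$. This proves the claim, and with it the first two assertions.

    Now suppose that $M$ does not halt. Let $N\le\infty$ be the number of distinct configurations it visits. They occur at the times $n<N$. Put
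    \[
        \mu_\alpha:=\sum_{n<N,\ \alpha_n=\alpha}2^{-n}\delta_{x_n},
        \qquad
        \tau_p:=\sum_{a<N}2^{-a}\delta_{p^{-a}/4},
        \qquad
        \tau:=\sum_{a+b<N}2^{-a-b}\delta_{2^{-a}3^{-b}/4},
    \]
    and let $\mu_\alpha^0$ be the part of $\mu_\alpha$ on which the tested counter is zero. At time $n$ the counters sum to at most $n$, and the next configuration has weight at least $2^{-n-1}$. These two facts give~\eqref{eq:inequalities}.
\end{proof}

For $N=\infty$, the measure $\tau_2$ is a rescaled copy of $\phi''$ from~\eqref{eq:ladder}, restricted to a neighborhood of zero.

We next pass from measures to convex functions. After introducing unknowns for partial sums and for the slack in each inequality, \eqref{eq:inequalities} becomes a list of equations
\[
    \mu_k=c\,I_p\mu_i+\mu_j,\qquad p\in\{1,2,3\},\quad c\in\mathbb Q_{>0},
\]
between positive measures $\mu_0=\delta,\mu_1,\dots,\mu_K$, in which some terms may be absent. Associate with $\mu_i$ the function $g_i(s):=\int(x-s)^+\,\mu_i(\rmd x)$. Then $I_p\mu_i$ corresponds to $g_i(ps)/p$. We replace each equation by
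\[
    g_k(s/3)=\tfrac cp\,g_i(ps/3)+g_j(s/3),\qquad 0\le s\le1,
\]
and for each $i$ we add the equation $g_i(\frac3{10}+\frac7{10}s)=0$. For later use, we also add the two trivial equations $g_i(s)=g_i(s)+0$ and $g_i(s)=0+g_i(s)$. Writing absent terms as $g_0(1)$, we obtain a finite system of the form
\begin{equation}\label{eq:system}
    g_0(s)=(\tfrac14-s)^+,
    \qquad
    g_k(\xi_3(s))=c\,g_i(\xi_1(s))+g_j(\xi_2(s)),
    \qquad 0\le s\le1.
\end{equation}
Here $c>0$ is rational and $\xi_1,\xi_2,\xi_3:[0,1]\to[0,1]$ are rational affine maps, all depending on the equation. Lemma~\ref{lem:inequalities} has the following consequences.
\begin{enumerate}
    \item[(S1)] If $M$ does not halt, then \eqref{eq:system} has a solution $g_i(s)=\int(x-s)^+\,\mu_i(\rmd x)$, where each $\mu_i$ is concentrated on $(0,\frac14]$ and has mass at most $B$. The integer $B$ can be computed from the list of equations. If $M$ cycles, the $g_i$ are rational and piecewise affine.
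    \item[(S2)] If convex functions defined near $[0,1]$ satisfy each equation in \eqref{eq:system} up to an affine function of $s$, then $M$ does not halt. If they are piecewise affine, $M$ cycles.
\end{enumerate}
Indeed, in (S2) the second derivatives on $(0,1)$ are concentrated on $(0,\frac3{10}]$ and satisfy the equations between measures on $(0,\frac13)$, hence everywhere.

It remains to express \eqref{eq:system} through a Jensen gap. A \emph{family} is a pair $(T,D)$, where $T\subset\R^5$ is a rational polytope with nonempty interior and $D:\R^5\to\R^5$ is a rational affine map such that $\mathrm{Id}+D$ and $\mathrm{Id}+2D$ are invertible. Its \emph{segments} are $[q,q+2Dq]$ for $q\in T$. Let $\varphi_T$ be the positive part of the minimum of the facet functions of $T$. By a change of variables,
\begin{equation}\label{eq:family}
    \int\varphi_T(q)\bigl[u(q)-2u(q+Dq)+u(q+2Dq)\bigr]\,\rmd q=\int\eta_{T,D}\,u
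\end{equation}
for a rational piecewise affine function $\eta_{T,D}$. If $u$ is convex on an open convex set containing the segments, then \eqref{eq:family} is nonnegative. By continuity, it vanishes exactly when $u$ is affine on every segment, including those which start on $\partial T$.

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
    We construct finitely many families, together with a convex function which is affine on their segments whenever $M$ does not halt. The families will depend on the solution in (S1) only through bounds computed from $B$ and the equations. They are therefore defined for every machine.

    \emph{The function.}
    Put $\lambda_i(t):=B(K+1)\bigl[t^2-(t-2i-\frac12)^2\bigr]$, an affine function of $t$. Given the solution in (S1), set
    \[
        F(t):=\max_{0\le i\le K}\bigl\{\lambda_i(t)+g_i(t-2i)\bigr\}.
    \]
    For $t\in[2i,2i+1]$ and $j\ne i$, we have $\lambda_i(t)-\lambda_j(t)\ge2B(K+1)\ge g_j(t-2j)$. Hence the $i$-th term attains the maximum on this interval. The function $F$ is a supremum of affine functions $at+b$ with a computable bound on $(a,b)$. The supremum $\hat F(x,r)$ of the corresponding forms $ax+br$ is convex and positively homogeneous, and it equals $rF(x/r)$ for $r>0$. Writing $q=(q',w)=(x,y,r,z,w)$, define
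    \[
        \Phi(q):=\hat F(x,r)+F(y)-w,
        \qquad
        \Psi(q):=F(z).
    \]
    Their values at the origin and their Lipschitz constants have computable bounds. The function $\max\{\Phi,\Psi\}$ is our counterpart of~\eqref{eq:ladder}.

    \emph{The equations.}
    With each three-term equation in \eqref{eq:system} we associate the segment $E(s)$, $0\le s\le1$, given by
    \begin{gather*}
        x=c\,(2i+\xi_1(s)),\qquad y=2j+\xi_2(s),\qquad r=c,\qquad z=2k+\xi_3(s),\\
        w=c\,\lambda_i(x/c)+\lambda_j(y)-\lambda_k(z).
    \end{gather*}
    The equation says precisely that $\Phi=\Psi$ on $E$. Let $c_-$ and $c_+$ be the least and greatest values of $c$. Choose a rational box $V\subset\R^4$ whose interior contains $\{0\}^3\times[0,1]$ and all $q'$ with $r\in[c_-,c_+]$ and $x/r,y,z\in[0,2K+1]$. For $\Lambda>0$, let $C^\pm_\Lambda:=\{(q',w):\Lambda|q'|_1\le\pm w\le1\}$. We take the following families, for large integers $W$ and $\Lambda$:
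    \begin{enumerate}
        \item[(F1)] $T=V\times[-W-1,-W+1]$, once with $Dq=(x,0,r,0,0)$ and once with $D\equiv e_z$;
        \item[(F2)] $T=V\times[W-1,W+1]$, with each of $D\equiv e_x$, $D\equiv e_y$ and $D\equiv e_r$;
        \item[(F3)] $T=E+C_\Lambda^\pm$ with $D\equiv\pm We_w$, for each $E$ and both signs.
    \end{enumerate}
    Here $W$ exceeds $|w|$ on every $E$, and is so large that $\Phi\ge\Psi$ on the segments of (F1) and $\Psi\ge\Phi$ on those of (F2). The number $\Lambda$ is a Lipschitz constant for $\Phi-\Psi$ in $q'$. Thus $\Psi\ge\Phi$ on the upward segments of (F3), and $\Phi\ge\Psi$ on the downward ones. It follows that $\max\{\Phi,\Psi\}$ is affine on all these segments.

    \emph{The initial crease.}
    We now cap this function by a maximum of six affine functions, one of whose creases is tied to the crease of $g_0$. On $[0,1]$, the function $F(z)=\lambda_0(z)+(\frac14-z)^+$ has two known affine pieces. Choose a rational simplex with vertices $n_0,\dots,n_5$ such that:
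    \begin{itemize}
        \item its interior contains a closed ball about $0$ which contains all subgradients of $\Phi$ and $\Psi$;
        \item $n_0$ and $n_1$ have the same $w$-component $\omega>0$, larger than that of the other vertices;
        \item the $z$-components of $n_0$ and $n_1$ are the two slopes of $F$ on $[0,1]$.
    \end{itemize}
    To find it, take a simplex around $0$ whose top face is an edge parallel to $e_y$ in $\{z=0\}$, dilate it by a large factor, and adjust the two $z$-components. Let $E_0(s):=(0,0,0,s,W')$. Choose affine functions $\ell_j$ with gradients $n_j$ such that $\max\{\ell_0,\ell_1\}=\Psi$ on $E_0$. If the integer $W'>W$ is large, then $\ell_0$ and $\ell_1$ lie below $\max\{\Phi,\Psi\}$ on the segments of (F1)--(F3). We add two families:
    \begin{enumerate}
        \item[(F4)] $T=E_0+C^-_{\Lambda'}$ with $D\equiv-\frac12(W'-W)e_w$;
        \item[(F5)] $T=E_0+C^+_{\Lambda'}$ with $D\equiv(R/\omega)e_w$, where $R$ is chosen below.
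    \end{enumerate}
    For large $\Lambda'$, these segments lie in $V\times[W-1,\infty)$, where $\Psi\ge\Phi$. Moreover, $\Psi\ge\max\{\ell_0,\ell_1\}$ on those of (F4), and the reverse inequality holds on those of (F5). Choose the constant terms of $\ell_2,\dots,\ell_5$ so negative that these functions lie below $\max\{\Phi,\Psi\}$ on the segments of (F1)--(F4) and on $E_0+C^+_{\Lambda'}$. Since their $w$-slopes are less than $\omega$, they stay below $\max\{\ell_0,\ell_1\}$ on the segments of (F5), whatever $R$ is. Consequently,
    \[
        f:=\max\{\Phi,\Psi,\ell_0,\dots,\ell_5\}
    \]
    is affine on the segments of all five families.

    Let $q_0$ be the point where all $\ell_j$ agree, and put $\gamma:=(\max_j\ell_j-\ell_0(q_0))/R$. With $q_0$ as origin, this is a gauge. By the first property of the simplex, $f=\max_j\ell_j$ outside a computable ball. Choose the integer $R$ so large that $\{\gamma<1\}$ contains this ball, the segments of (F1)--(F4), and $E_0+C^+_{\Lambda'}$. Along each segment of (F5), $\gamma$ increases by exactly $2$, so these segments end in $\{2\le\gamma<3\}$. The sum $\eta$ of the densities~\eqref{eq:family} is thus a gap density, and $u:=(f-\ell_0(q_0))/R$ proves (a).

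    \emph{Recovering the run.}
    Let $u$ be as in (b), so that $u$ is affine on all segments. We keep the original coordinates. By (F1), (F2) and Lemma~\ref{lem:segments}, there are convex functions $F_1,F_2,F_3$, defined near $[0,2K+1]$, such that
    \[
        u(q',-W)=rF_1(x/r)+F_2(y),
        \qquad
        u(q',W)=F_3(z)
    \]
    up to affine functions of $q'$. The second identity holds on $V$. The first holds for $r\in[c_-,c_+]$ and $x/r,y,z\in[0,2K+1]$.

    Apply Lemma~\ref{lem:segments}(i) to $(s,t)\mapsto u(E(s)\pm te_w)$, using (F3). It shows that the restrictions of $u$ to $E$ and to its projections onto $\{w=-W\}$ and $\{w=W\}$ differ by affine functions of $s$. Hence, up to such a function,
    \[
        F_3(2k+\xi_3(s))=c\,F_1(2i+\xi_1(s))+F_2(2j+\xi_2(s)).
    \]
    The trivial equations show that $F_1,F_2,F_3$ agree up to affine functions on each $[2i,2i+1]$. Finally, at the upper ends of the segments of (F5) starting on $E_0$, the function $Ru=R\gamma$ equals $(\frac14-s)^+$ up to an affine function. By (F5), (F4) and Lemma~\ref{lem:segments}(i), the same is true of $RF_3(s)$. Thus the functions $g_i(s):=RF_3(2i+s)$ satisfy the hypothesis of (S2), which proves (b).
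\end{proof}

\section{Every gap density fits into a Delzant polytope}\label{sec:realization}

\begin{proposition}\label{prop:realization}
    From a gauge $\gamma$ and a gap density $\eta$ on $\R^5$ one can compute a Delzant polytope $P$ of dimension $9$ with $L_P\ge0$ on $\Ccal(P)$ and the following properties.
    \begin{enumerate}
        \item[(a)] If $u:\R^5\to\R$ is convex, $\int\eta u=0$, and $u=\gamma$ on $\{\gamma\ge1\}$, then $L_P$ vanishes on a continuous convex function which is not affine. This function is rational and piecewise affine if $u$ is.
        \item[(b)] If $L_P(f)=0$ for some non-affine $f\in\Ccal(P)$, then there is a convex function $u$ on a neighborhood of $\{\gamma\le3\}$ with $\int\eta u=0$ and $u=\gamma$ on $\{2\le\gamma\le3\}$. It is piecewise affine if $f$ is.
    \end{enumerate}
\end{proposition}

The polytope will project to $\R^5$, and most of its fibres will be close to $[-1,1]^4$. We write $\eta$ into the fibres by moving many small facets. The following lemma provides groups of facets whose effect is exactly linear. For a polytope $S\subset\R^3$, put $\mathcal E(S):=\sigma(\partial S)-3|S|$.

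\begin{lemma}\label{lem:linear}
    Let $s_1,\dots,s_J\in\{\pm1\}$. For every sufficiently small rational $l>0$, there is a Delzant polytope $S=-S\subset\R^3$ with $J$ symmetric groups of facets, all these facets being pairwise disjoint, such that the following holds. For $|h_1|,\dots,|h_J|\le l/10$, let $S(h)$ be obtained by replacing $\ell_E\ge0$ with $\ell_E\ge h_i$ for each facet $E$ of the $i$-th group. Then $S(h)$ has the same normal fan as $S$, and
    \[
        \mathcal E(S(h))=2l\sum_is_ih_i,
        \qquad
        \Theta\bigl(S(h)\times[-b,b]\bigr)\le\tfrac1{20}\quad\text{for }0<b\le1.
    \]
\end{lemma}

\begin{proof}
    Start from the rectangle $[-a,a]\times[-1,1]$, with $a$ close to $1$. At the corner with facet functions $\ell_1=a-p_1$ and $\ell_2=1-p_2$, impose
    \[
        \ell_2\ge\sum_{j=1}^{30J}(2jl-\ell_1)^+,
    \]
    and do the same at the opposite corner. The result is a Delzant polygon $G$. Each of the two corners is replaced by a chain of edges of lattice length $2l$, with normals $(j,1)$ in the coordinates $(\ell_1,\ell_2)$. Moving an inner edge of the chain inwards by $h$ lengthens it by $2h$ and shortens each neighbor by $h$. The lattice perimeter is unchanged, and the area decreases by $2lh+h^2$. For the prism $G\times[-(1-l),1-l]$ we have $\mathcal E=2(1-l)\sigma(\partial G)-(4-6l)|G|$. Moving the corresponding side facet therefore changes $\mathcal E$ by
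    \begin{equation}\label{eq:side}
        (4-6l)(2lh+h^2).
    \end{equation}

    Next consider a vertex of the prism over an inner vertex of the chain, with facet functions $\ell_1,\ell_2,\ell_3$, the last one belonging to the top facet. Cut off this vertex by $\ell_1+\ell_2+\ell_3\ge l$. Then cut off one of the new edges by
    \[
        \ell_1+\ell_2+2\ell_3\ge l+\varepsilon,\qquad 0<\varepsilon<l.
    \]
    Both cuts are standard blow-ups and preserve the Delzant condition. Put $X:=\ell_1+\ell_2+\ell_3-l$ and $Y:=\ell_3$. The second cut removes segments of lattice length $l+X-Y$ over the triangle $X,Y\ge0$, $X+Y\le\varepsilon$, hence the volume $l\varepsilon^2/2$. The four adjacent facets lose the areas $l\varepsilon-\varepsilon^2/2$, $l\varepsilon+\varepsilon^2/2$, $\varepsilon^2/2$ and $\varepsilon^2/2$, and the new facet has area $l\varepsilon$. So this cut changes $\mathcal E$ by
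    \begin{equation}\label{eq:edge}
        -l\varepsilon-\tfrac14(4-6l)\varepsilon^2.
    \end{equation}

    A group consists of one side facet, four facets of the second kind with a common value of $\varepsilon$, and the five opposite facets. The chain is long enough to separate all the chosen edges and vertices by at least two further edges. Their effects then add. By \eqref{eq:side} and \eqref{eq:edge}, the quadratic terms cancel, and moving a group by $h$ changes $\mathcal E$ by
    \[
        2\bigl[(8-12l)(l-\varepsilon)-4l\bigr]h.
    \]
    For the $i$-th group take $\varepsilon:=l-(4+s_i)l/(8-12l)$, which is close to $\frac38l$ or $\frac58l$. The change is then $2ls_ih$, and no edge collapses for $|h|\le l/10$.

    The number $\mathcal E(S)$ is a rational affine function of $a$ which tends to $8-8a$ as $l\to0$. We choose $a$ to be its zero. The six large facets of $S$ have $d_E\to1$. All others have bounded $d_E$ and area tending to zero, uniformly in $h$. Taking the product with $[-b,b]$ multiplies their volume fractions by $\frac34$ and adds two facets with $d_E=b$. This gives the bound on $\Theta$.
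\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:realization}]
    Write $C_j:=\{\gamma=\gamma_j\}$. Closing up the polytope will create a small positive measure in $\{\gamma\ge2\}$. We begin by preparing terms which absorb it, separately in each cone $C_j$.

    \emph{Step 1: correction terms.}
    In the interior of $C_j\cap\{1<\gamma<2\}$, choose a rational simplex $\Delta_j$ with vertices $v_{j0},\dots,v_{j5}$ and barycenter $o_j$. Let $\varphi\ge0$ be an even rational piecewise affine function with $\varphi(0)>0$. Take its support so small that it lies in $\frac1{12}(\Delta_j-o_j)$, and that its translates by the $v_{ji}$ lie in the interior of $C_j\cap\{1<\gamma<2\}$. Put
    \[
        \eta_j:=\sum_{i=0}^5\varphi(\cdot-v_{ji})-6\,\varphi(\cdot-o_j).
    \]
    This function annihilates affine functions. If $u\ge0$ is convex and $u(o_j)=0$, then $u\le\frac1{12}\sum_iu(v_{ji})$ on $o_j+\operatorname{supp}\varphi$. Jensen's inequality at the points $v_{ji}$ therefore gives
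    \begin{equation}\label{eq:margin}
        \int\eta_ju\ge\frac12\sum_i\int\varphi(\cdot-v_{ji})\,u.
    \end{equation}

    For rational $a>0$, the function $k_a(q):=\max\{a,q_1,\dots,q_5,-q_1-\dots-q_5\}$ is unimodular. The difference $k_a-k_0$ is supported on a simplex of size proportional to $a$. It has barycenter $0$ and integral $c_5a^6$, with $c_5>0$ rational. For a small rational $a_0>0$ and $|a-a_0|\le a_0/2$, set
    \[
        \zeta_a:=\sum_{i=0}^5(-1)^{5-i}\binom5i\bigl(k_{a+ia_0}-k_{a_0+ia_0}\bigr).
    \]
    This function is supported where $\varphi\ge\varphi(0)/2$, its first moments vanish, and
    \[
        \int\zeta_a=720\,c_5a_0^5\,(a-a_0),
        \qquad |\zeta_a|\le32\,|a-a_0|.
    \]
    Thus every small rational number is the integral of some $\zeta_a$ with $a$ rational and $|\zeta_a|\le\varphi/2$. Since $v_{j0},\dots,v_{j5}$ are affinely independent, there is $\beta_0>0$ with the following property.
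    \begin{enumerate}
        \item[($*$)] Let $\beta_j$ be a positive measure on $\{\gamma\le5\}$ with rational mass at most $\beta_0$ and rational first moments. Then there are rational $a_{j0},\dots,a_{j5}$ such that $|\zeta_{a_{ji}}|\le\varphi/2$ and $\beta_j+\sum_i\zeta_{a_{ji}}(q-v_{ji})\,\rmd q$ annihilates affine functions.
    \end{enumerate}
    Let $\chi$ be a positive rational multiple of $(\gamma-2)^+$ whose integral over $\{\gamma\le5\}$ is at most $\beta_0/3$, and define
    \[
        \tilde\eta:=\eta+\sum_j\eta_j+\chi+\sum_{j,i}\zeta_{a_{ji}}(\cdot-v_{ji}).
    \]
    Apply Lemma~\ref{lem:unimodular} to $\eta+\sum_j\eta_j+\chi$, and repeat each term of the last sum $N$ times. This gives
    \[
        N\tilde\eta=\sum_{i=1}^Js_ih_i,\qquad s_i=\pm1,
    \]
    with unimodular $h_i$. The parameters $a_{ji}$ enter only through translates of the functions $k_a$, and they affect these only on a compact subset of $\{\gamma<2\}$. Until Step~4 we take all $a_{ji}=a_0$.

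    \emph{Step 2: a singular polytope.}
    Take $l$ and $S$ from Lemma~\ref{lem:linear}. Choose a rational $\kappa>0$ such that $|\kappa h_i|\le l/10$ on $\{\gamma\le5\}$ for all admissible parameters, and put $S_q:=S(\kappa h(q))$ and $c_0:=4l\kappa N$. On $\R^5\times\R^3\times\R$ we use the lattice $\kappa^{-1}\Z^5\times\Z^4$, for which the functions $\kappa h_i$ are unimodular. We keep the measure $\rmd q$ on $\R^5$, which multiplies $L_P$ by a positive constant.

    Apply the second part of Lemma~\ref{lem:unimodular} to $(\gamma-4)^+$, with a large multiple and a small perturbation, and subtract the constant piece. We obtain a unimodular function $k\ge0$ which vanishes on $\{\gamma\le\frac72\}$. With $b:=1-\kappa k$, we can arrange that $\{b\ge0\}\subset\{\gamma<5\}$ and that $\{0\le b<1\}$ has arbitrarily small volume. In particular, we may assume that
    \begin{equation}\label{eq:closing}
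        \int_{\{b\ge0\}}2(1-b)\,|S_q|\,\rmd q\le c_0\beta_0/3.
    \end{equation}
    Since the $h_i$ are convex and $b$ is concave,
    \[
        P_0:=\{(q,p,t):\ b(q)\ge0,\ p\in S_q,\ |t|\le b(q)\}
    \]
    is a rational convex polytope. It is invariant under $\iota(q,p,t):=(q,-p,-t)$. The projection of the signed measure $\sigma-4\,\rmd x$ to $\R^5$ has density
    \begin{equation}\label{eq:density}
        2b\,\sigma(\partial S_q)+2|S_q|-8b\,|S_q|
        =c_0\,b\,\tilde\eta+2(1-b)|S_q|
    \end{equation}
    on $\{b\ge0\}$. This density is continuous. It equals $c_0\tilde\eta$ on $\{\gamma\le\frac72\}$ and is strictly positive where $\gamma\ge3$.

    Call a point of $P_0$ smooth if the primitive normals of the facets through it extend to a lattice basis. Every point over $\{\gamma<\frac72\}$ is smooth. Indeed, $b=1$ there, the fibre has a smooth normal fan, and a point lies on at most one of its moving facets. This facet contributes the normals $(-v,n_E)$, where $v$ runs through the active slopes of one unimodular function. For the same reason, a point with $b(q)>0$ is smooth whenever it lies on at most one facet of its fibre.

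    \emph{Step 3: resolution.}
    The canonical resolution of singularities~\cite{BiMi97} is a composition of blow-ups with centers over the singular locus, and all automorphisms lift to it. For the toric variety of $P_0$ it is therefore toric and $\iota$-equivariant. Subtracting a small multiple of a suitable invariant exceptional divisor from the polarization gives the following. There are finitely many rational affine functions $m_i\ge0$ on $P_0$, permuted by $\iota$ and each vanishing on $P_0$ exactly along a non-smooth face, such that
    \[
        P_\varepsilon:=P_0\cap\bigcap_i\{m_i\ge\varepsilon\}
    \]
    is Delzant, with a fixed normal fan, for all small rational $\varepsilon>0$. The part removed lies within distance $O(\varepsilon)$ of the non-smooth faces. In particular, nothing changes over a neighborhood of $\{\gamma\le3\}$.

    Since the normals do not depend on $\varepsilon$, there is $b_0>0$ such that every fibre of $P_\varepsilon$ with $b(q)\le b_0$ is thin. By Lemma~\ref{lem:fibre} with $h=1$, the projected density is positive at such $q$, provided the fibre has interior points. Over $\{b\ge b_0\}$, the fibres of $P_0$ form a compact family with a fixed normal fan. By Step~2, the cuts stay within distance $O(\varepsilon)$ of their faces of codimension two. Hence each fibre loses volume $o(1)$ and each of its facets loses area $o(1)$, uniformly in $q$. Surface area is monotone under inclusion of convex sets, so the new facets also have area $o(1)$. Their numbers $d_E$ and their densities are bounded. For small $\varepsilon$ we conclude that, over $\{b\ge b_0\}$, the fibres satisfy $\Theta\le\frac1{10}$ and the projected density is uniformly close to~\eqref{eq:density}.

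    Let $Q$ be the projection of $P_\varepsilon$, and let $\rho$ be the projection of its measure $\sigma-4\,\rmd x$. Facets lying over $\partial Q$ contribute a positive measure to $\rho$. The area argument, applied to $P_0$ itself, shows that $\rho$ converges to~\eqref{eq:density} in total variation. By \eqref{eq:closing} and the choice of $\chi$, for small $\varepsilon$ we have
    \[
        \rho/c_0=\Bigl(\eta+\sum_j\eta_j\Bigr)\rmd q+\beta,
    \]
    where $\beta$ is a positive measure of mass at most $\beta_0$ with support $Q\cap\{\gamma\ge2\}$.

    \emph{Step 4: exact balancing.}
    The measure $\beta$ does not charge the boundaries of the cones $C_j$. Its restrictions $\beta_j$ to the cones have rational mass and first moments, since these are computed from integrals of polynomials over rational polytopes. Choose the parameters $a_{ji}$ according to ($*$), and change the fibres over $\{\gamma<2\}$ accordingly. No cuts were made there. The resulting set $P$ is compact, connected and locally convex, hence convex. It is Delzant by Step~2. Its projected measure satisfies
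    \begin{equation}\label{eq:decomposition}
        \rho/c_0=\eta\,\rmd q+\sum_j\rho_j,
        \qquad
        \rho_j:=\Bigl(\eta_j+\sum_i\zeta_{a_{ji}}(\cdot-v_{ji})\Bigr)\rmd q+\beta_j.
    \end{equation}
    Each $\rho_j$ is concentrated on $C_j\cap\{\gamma\ge1\}$ and annihilates affine functions. In particular, $\rho$ has mass zero, so the constant $A$ in~\eqref{eq:DF} equals $4$. For $u$ as in (a), the function $(q,p,t)\mapsto u(q)$ is not affine on $P$, and \eqref{eq:decomposition} shows that $L_P$ vanishes on it. This proves (a).

    \emph{Step 5: positivity and equality.}
    Let $f\in\Ccal(P)$. Replacing $f$ by $\frac12(f+f\circ\iota)$ preserves $L_P(f)$, and the result is affine only if $f$ is. So assume that $f=f\circ\iota$. Put $u(q):=f(q,0,0)$ and $h:=f-u\ge0$. Both are integrable, since $u$ is bounded below and $u\le f$. Lemma~\ref{lem:fibre} applies to $h$ on almost every fibre, and $\frac{45}{11}-4=\frac1{11}$. Hence
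    \[
        L_P(f)\ge\int u\,\rmd\rho+\frac1{11}\int_Ph.
    \]
    Let $u_j$ be a supporting affine function of $u$ at $o_j$. Applying \eqref{eq:margin} to $u-u_j$ and using $|\zeta_{a_{ji}}|\le\varphi/2$, we obtain
    \[
        L_P(f)\ge c_0\int\eta u+c_0\sum_j\int(u-u_j)\,\rmd\beta_j+\frac1{11}\int_Ph.
    \]
    All terms are nonnegative, so $L_P(f)\ge0$.

    Suppose that $L_P(f)=0$ and that $f$ is not affine. Then $f=u$ in the interior of $P$, $\int\eta u=0$, and $u=u_j$ on $C_j\cap\{\gamma\ge2\}\cap\operatorname{int}Q$. Any two of these sets share a piece of the hyperplane $\{\gamma_i=\gamma_j\}$, so $u_i-u_j=t_{ij}(\gamma_i-\gamma_j)$. For distinct $i,j,k$, the forms $\gamma_i-\gamma_j$ and $\gamma_j-\gamma_k$ are independent. Hence all $t_{ij}$ have a common value $t$, and $t\ge0$ by convexity. After subtracting an affine function, $u=t\gamma$ on $\{\gamma\ge2\}\cap\operatorname{int}Q$. If $t=0$, convexity forces $u=0$ on $\operatorname{int}Q$, which we have excluded. Thus $u/t$ has the properties in (b).

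    \emph{Step 6: computability.}
    All the data chosen above are finite and rational, including the triangulations and the functions $m_i$. At each step, the requirements on them can be checked. They are lattice conditions, inequalities between integrals of rational piecewise polynomials, or first-order statements about real numbers, such as the bounds on the fibres for all $q$. Statements of the last kind are decidable by Tarski's theorem~\cite{Ta51}. We have shown that admissible choices exist, so an exhaustive search finds them.
\end{proof}

\section{No algorithm decides K-polystability}\label{sec:undecidable}

\begin{proof}[Proof of Theorem~\ref{thm:machines}]
    Apply Proposition~\ref{prop:gap} to $M$, and Proposition~\ref{prop:realization} to the resulting pair $(\gamma,\eta)$. Rescaling the first five coordinates turns the lattice into $\Z^9$. By the two propositions, $L_P\ge0$ on $\Ccal(P)$, and $L_P$ has a non-affine zero exactly when $M$ does not halt. In that case it has a continuous one. It has a piecewise affine non-affine zero exactly when $M$ cycles, and then it has a rational one. The three assertions now follow from Proposition~\ref{prop:known}.
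\end{proof}

By Minsky's theorem~\cite[Chapter~14]{Mi67}, every Turing machine with a given input can be effectively simulated by a two-counter machine started from zero counters. We can let the simulation halt when the output is $0$, and enter a cycle when the output is $1$. The computations with output $0$ and those with output $1$ are recursively inseparable. Thus there is no algorithm which terminates on every two-counter machine, accepts those which halt, and rejects those which cycle.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Given $M$, take $P$ from Theorem~\ref{thm:machines} and form $P':=P\times[-1,1]^{n-9}$. If $M$ halts, a product metric on $X_{P'}=X_P\times(\mathbb P^1)^{n-9}$ has constant scalar curvature, and $(X_{P'},H_{P'})$ is K-polystable by~\cite{BeDaLu20}. If $M$ cycles, the function from Theorem~\ref{thm:machines}(ii), regarded as a function on $P'$, is a zero of $L_{P'}$. Then $(X_{P'},H_{P'})$ is not K-polystable, even with respect to toric test configurations, and it has no cscK metric. An algorithm for either question would therefore separate halting from cycling machines.
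\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
    For fixed $P$ and $k$, the value of $L_P$ on a maximum of $k$ affine functions is a semialgebraic function of their real coefficients. By Tarski's theorem, one can decide whether it is positive whenever the maximum is not affine on $P$. If $B$ were as in (i), this test with $k=B(P)$ would accept the polytopes of halting machines and reject those of cycling machines, which is impossible.

    For (ii), suppose that ZFC is consistent and settles the existence question for every $P$. Given $M$, search through all proofs until one settles it for the associated polytope. If $M$ halts or cycles, ZFC verifies this finite computation, and it also proves Theorem~\ref{thm:machines}. By consistency, the search then returns the correct answer. It always terminates, so it again separates halting from cycling machines.
\end{proof}

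\end{document}
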